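\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ob}{\operatorname{ob}}
\newcommand{\Z}{\mathbf Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\ep}{\varepsilon}
\newcommand{\cH}{\mathcal H}

\begin{document}

\title{Self Extensions for Finite Groups of Lie Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all finite groups of Lie type that have a simple module with a nonsplit self extension in the defining characteristic $p$. They are the symplectic groups $\Sp_{2n}(p)$ over the prime field and five small groups that are not perfect. This proves a conjecture of Humphreys for all primes and all fields. For $\Sp_{2n}(p)$ with $p$ odd, we also show that the space of self extensions has dimension at most one. We give a combinatorial condition on the highest weight that is necessary for it to be nonzero, and sufficient when $p$ is large.
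\end{abstract}

\maketitle

\section{Introduction}

A finite group of Lie type is the group $\Gamma=G^F$ of fixed points of a Steinberg endomorphism $F$ of a simple, simply connected algebraic group $G$ in characteristic $p$. Its simple modules in characteristic $p$ are restrictions of simple $G$-modules. A simple $G$-module has no nonsplit extension by itself, but it may acquire one on restriction to $\Gamma$. This already happens for two of the simple modules of $\SL_2(p)$, $p$ odd.

Self extensions for Frobenius kernels were studied in \cite{And}, where they were shown to vanish unless $p=2$ and $G$ has type $C_n$. Humphreys \cite{Hum} constructed self extensions for $\Sp_4(p)$ and conjectured that, among Chevalley groups, they are a phenomenon of type $C_n$. Bendel, Nakano and Pillen confirmed this for $p\geq 3(h-1)$, where $h$ is the Coxeter number \cite{BNP1,BNP2}. For smaller primes they proved vanishing when the field is large compared with $h$ \cite{BNP3}. In the other direction, Tiep and Zalesskii \cite{TZ} obtained self extensions for $\Sp_{2n}(p)$, $p$ odd, from the Weil representations. Pillen \cite{Pil} found further families, some of them under the assumption of Lusztig's character formula. To our knowledge the conjecture has remained open over every fixed finite field once the rank is large.

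In this paper we prove it with no restriction on the prime, the field or the rank, and we include the twisted, Suzuki and Ree groups. For $\Sp_{2n}(p)$ with $p$ odd we bound the space of self extensions and determine it completely for large $p$.

The main tool comes from the work of Grantcharov and Serganova on the queer Lie superalgebra \cite[Section~4]{GS}. They detect a self extension on the invariants of the nilpotent radical of a parabolic subalgebra, where it becomes a computation for the Levi subalgebra. For a finite group this cannot be done directly, since a highest weight vector need not lift to an invariant vector of the extension. We first restore a weight grading, using the induction functor of Bendel, Nakano and Pillen. We then take invariants for one minimal parabolic subgroup after another, passing from a Borel subgroup to its opposite. A nonsplit extension must be detected at one of these steps, by a Levi subgroup of semisimple rank one. Passing between adjacent Borel subgroups in this way is familiar from the theory of Frobenius kernels; compare \cite{And} and \cite[II.9]{Jan}.

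In Section~\ref{s2} we fix notation and state the main results, Theorems~\ref{main} and~\ref{mainsp}. In Section~\ref{s3} we pass from $\Gamma$ to the kernel of $F$. In Section~\ref{s4} we carry out the reduction to rank one, Proposition~\ref{rankone}. In Section~\ref{s5} we prove the vanishing part of Theorem~\ref{main}. Section~\ref{s6} treats the symplectic groups in odd characteristic. Finally, in Section~\ref{s7} we construct a self extension for $\Sp_{2n}(2)$.

\section{Preliminaries and main theorem}\label{s2}

\subsection{General definitions}
Let $k=\overline{\mathbf F}_p$, and let $G$ be a simple, simply connected algebraic group over $k$. Fix a maximal torus $T$ and a Borel subgroup $B=TU$, whose roots we call positive. We write $X$ for the weight lattice, $\Phi$ for the root system and $W$ for the Weyl group. We fix a $W$-invariant inner product on $X\otimes\mathbf R$. Type $A_1$ is regarded as $C_1$. Our reference for algebraic groups is \cite{Jan}.

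For a dominant weight $\nu$, let $L(\nu)$, $V(\nu)$ and $H^0(\nu)$ be the simple, Weyl and induced modules of highest weight $\nu$. Every weight $\eta$ of these modules satisfies
\begin{equation}\label{weights}
|\eta|\leq|\nu|,\qquad \eta\equiv\nu \pmod{\Z\Phi}.
\end{equation}
For a root $\alpha$, we denote by $e_\alpha^{(j)}$ and $f_\alpha^{(j)}=e_{-\alpha}^{(j)}$ the divided powers of the Chevalley root vectors.

We use the following theorem of Smith \cite[II.2.11]{Jan}. Let $P\supset B$ be a parabolic subgroup with unipotent radical $R$. Then $L(\nu)^R$ is the simple module of highest weight $\nu$ for the Levi subgroup. It is the sum of the weight spaces whose weights differ from $\nu$ by a combination of roots of the Levi subgroup.

\subsection{Steinberg endomorphisms}
Let $F$ be a Steinberg endomorphism of $G$ preserving $T$ and $B$, and put $\Gamma=G^F$. There are a real number $q>1$, a permutation $\alpha\mapsto\alpha'$ of $\Phi$, and powers $q_\alpha$ of $p$ such that
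\[
|F^*\gamma|=q|\gamma|\quad(\gamma\in X),\qquad F^*\alpha'=q_\alpha\alpha\quad(\alpha\in\Phi).
\]
For the Suzuki and Ree groups, $q^2$ is an odd power of $p$ and $q_\alpha=qp^{\pm1/2}$, according to the length of $\alpha$. For all other groups $q_\alpha=q$. Thus $q\geq p$ unless $\Gamma$ is ${}^2B_2(2)$, ${}^2G_2(3)$ or ${}^2F_4(2)$. The pullback of a $G$-module $Y$ along $F$ is denoted by $Y^F$.

Let $K$ be the scheme-theoretic kernel of $F$. It is an infinitesimal normal subgroup, and $F$ identifies $G/K$ with $G$. The distribution algebra of $K$ has a triangular decomposition in which a root $\alpha$ contributes the elements $e_\alpha^{(j)}$, $0\leq j<q_\alpha$. Every $\xi\in F^*X$ is a character of $KT$ that is trivial on $K$. For $KT$-modules $M$ and $N$, the $\xi$-weight space of $\Ext^1_K(M,N)$ is $\Ext^1_{KT}(M\otimes\xi,N)$.

A dominant weight $\lambda$ is \emph{restricted} if $\langle\lambda,\alpha^\vee\rangle<q_\alpha$ for all simple roots $\alpha$. The modules $L(\lambda)$ with $\lambda$ restricted are exactly the simple $k\Gamma$-modules, and they remain simple over $K$; see \cite{St1,St2} and \cite[II.3.15]{Jan}. From now on $\lambda$ is restricted and $L=L(\lambda)$.

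\subsection{Primitive vectors}
For $w\in W$, let $B_w=TU_w$ be the conjugate of $B$ by $w$. A weight vector of a $KT$-module is \emph{$w$-primitive} if it is fixed by $K\cap U_w$. For $w=1$ we just say \emph{primitive}. Every nonzero $KT$-module contains a nonzero $w$-primitive vector. Since $L$ is simple over $K$, its $w$-primitive vectors are the multiples of an extremal vector $v_w$ of weight $w\lambda$.

\begin{lem}\label{leading}
Let $H$ be a $KT$-module. Taking the coefficient of $v_w$ embeds the space of $w$-primitive vectors of weight $w\lambda+\eta$ in $L\otimes H$ into the weight space $H_\eta$.
\end{lem}

\begin{proof}
Write a nonzero $w$-primitive vector as $\sum_j a_j\otimes h_j$, where $\{h_j\}$ is a weight basis of $H$. Among the $j$ with $a_j\neq0$, choose one for which the weight of $h_j$ is minimal in the order defined by $B_w$. Apply a raising operator and take the coefficient of $h_j$. We find that $a_j$ is $w$-primitive, so it is a nonzero multiple of $v_w$.
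\end{proof}

\subsection{The symplectic group}
For $G=\Sp_{2n}$ we use orthonormal coordinates $\ep_1,\dots,\ep_n$. The long simple root is $\alpha_n=2\ep_n$, the fundamental weights are $\omega_i=\ep_1+\dots+\ep_i$, and $\rho=(n,\dots,1)$. We put $\omega_0=0$. The natural module $V=L(\omega_1)=V(\omega_1)=H^0(\omega_1)$ has a basis $b_{\pm1},\dots,b_{\pm n}$, with $b_{\pm i}$ of weight $\pm\ep_i$.

Let $q=p$ be odd, and write $\lambda+\rho=(x_1,\dots,x_n)$. We call $\lambda$ \emph{admissible} if the following two conditions hold.
\begin{enumerate}
\item[(A1)] $x_n=\frac{p\pm1}{2}$, that is, $\langle\lambda,\alpha_n^\vee\rangle\in\big\{\frac{p-3}{2},\frac{p-1}{2}\big\}$.
\item[(A2)] For every $i<n$, the number of entries among $x_i,\dots,x_{n-1}$ congruent to $\frac12$ modulo $p$ is at most the number congruent to $-\frac12$.
\end{enumerate}
For $p$-regular $\lambda$, condition (A2) follows from (A1).

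\subsection{Main theorem}

\begin{thm}\label{main}
There is a simple $k\Gamma$-module $L$ with $\Ext^1_\Gamma(L,L)\neq0$ if and only if one of the following holds:
\begin{enumerate}
\item[$1.$] $q=p$ and $G$ has type $C_n$, $n\geq1$, or $q=2$ and $G$ has type $B_n$. In both cases $\Gamma\cong\Sp_{2n}(p)$.
\item[$2.$] $\Gamma$ is one of $\SU_3(2)$, $G_2(2)$, ${}^2B_2(2)$, ${}^2G_2(3)$, ${}^2F_4(2)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{mainsp}
Let $p$ be odd, $\Gamma=\Sp_{2n}(p)$ and $L=L(\lambda)$ with $\lambda$ restricted.
\begin{enumerate}
\item[$1.$] $\dim\Ext^1_\Gamma(L,L)\leq1$.
\item[$2.$] If $\lambda$ is not admissible, then $\Ext^1_\Gamma(L,L)=0$.
\item[$3.$] There is a bound $p_0(n)$ such that $\Ext^1_\Gamma(L,L)\cong k$ for all $p\geq p_0(n)$ and all admissible $\lambda$.
\end{enumerate}
\end{thm}

Only part 3 uses Lusztig's character formula. We do not know whether it holds for every odd $p$.

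\begin{cor}\label{lifts}
Suppose $\Gamma$ is not listed in Theorem~\ref{main}. An ordinary character of $\Gamma$ whose reduction modulo $p$ is irreducible is afforded by a representation over the Witt ring of $k$. It is the only ordinary character with that reduction.
\end{cor}

\begin{proof}
Let $L$ be the reduction. As $\Ext^1_\Gamma(L,L)=0$, the universal deformation ring of $L$ is a quotient of the Witt ring \cite{Maz}. It maps to a ring of characteristic zero, so it is the Witt ring. Every lift of $L$ is then a scalar extension of the universal one.
\end{proof}

\section{Induction to the algebraic group}\label{s3}

For a $G$-module $Q$, put $\cH^i(Q)=H^i(G,\End_k(L)\otimes Q)$. We recall a construction of Bendel, Nakano and Pillen; see \cite{BNP4}.

The quotient $G/\Gamma$ is affine, so induction from $\Gamma$ to $G$ is exact. The Lang map identifies $G/\Gamma$ with $G$, on which $G$ acts by $g\cdot x=gxF(g)^{-1}$. With this action,
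\begin{equation}\label{shapiro}
\Ext^1_\Gamma(L,L)\cong\cH^1(k[G]).
\end{equation}
The good filtration of $k[G]$ as a $G\times G$-module \cite[II.4.20]{Jan} gives an increasing filtration with sections
\[
Q_\nu=H^0(\nu)\otimes (V(\nu)^*)^F,
\]
one for each dominant weight $\nu$. The sections can be taken in any enumeration of the dominant weights that refines the dominance order. The functors $\cH^i$ commute with direct limits.

Define a $G$-module $Y(\nu)$ by
\[
Y(\nu)^F=\Ext^1_K\big(L,L\otimes H^0(\nu)\big).
\]

\begin{lem}\label{sections}
We have $\cH^1(Q_0)=0$. If $\nu\neq0$, then
\[
\cH^0(Q_\nu)=0,\qquad \cH^1(Q_\nu)\cong\Hom_G\big(V(\nu),Y(\nu)\big).
\]
\end{lem}

\begin{proof}
The first assertion says that $\Ext^1_G(L,L)=0$ \cite[II.2.12]{Jan}.

Let $\nu\neq0$, and write $\Ext^j_K(L,L\otimes H^0(\nu))=Y_j^F$. The Hochschild--Serre spectral sequence for $K\subset G$ is
\[
E_2^{ij}=\Ext^i_G(V(\nu),Y_j)\Rightarrow\cH^{i+j}(Q_\nu).
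\]
A nonzero $K$-homomorphism of weight $F^*\gamma$ sends $v_1$ to a nonzero primitive vector of weight $\lambda+F^*\gamma$. By Lemma~\ref{leading} and \eqref{weights}, every weight $\gamma$ of $Y_0$ therefore satisfies $|\gamma|\leq|\nu|/q<|\nu|$. On the other hand, $\Ext^i_G(V(\nu),L(\gamma))\neq0$ implies $\gamma\geq\nu$, by \cite[II.4.13]{Jan} and induction on $\gamma$. In particular it implies $|\gamma|\geq|\nu|$. Hence $E_2^{i0}=0$ for all $i$, and the lemma follows.
\end{proof}

\section{Parabolic invariants}\label{s4}

\subsection{Primitive lifts}
Let $H$ be a finite-dimensional $G$-module, and let $\gamma\in X$ be a nonzero weight such that
\begin{equation}\label{small}
|\eta|\leq|\gamma|\qquad\text{for all weights $\eta$ of $H$}.
\end{equation}
Put $\xi=F^*\gamma$ and $N=L\otimes H$. Then $|\eta|<|\xi|$ for all weights $\eta$ of $H$. Consider an exact sequence of $KT$-modules
\begin{equation}\label{ext}
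0\to N\to M\to L\otimes\xi\to0.
\end{equation}
A \emph{$w$-lift} is a $w$-primitive vector of $M$ of weight $w\lambda+\xi$ that maps to $v_w$. There is at most one, by Lemma~\ref{leading}, because $\xi$ is not a weight of $H$.

\begin{lem}\label{ends}
\begin{enumerate}
\item[$(a)$] If $\xi$ is dominant for $B_w$, then a $w$-lift exists.
\item[$(b)$] If $-\xi$ is dominant for $B_w$ and a $w$-lift exists, then \eqref{ext} splits.
\end{enumerate}
\end{lem}

\begin{proof}
In this proof $\sigma$ denotes a sum of roots of $B_w$, possibly empty.

(a) Let $v\in M$ be any preimage of $v_w$ of weight $w\lambda+\xi$. A raising operator sends $v$ into $N$. The weights of $N$ have the form $w\lambda-\sigma+\eta$, with $\eta$ a weight of $H$. If $v$ were not $w$-primitive, some such $\eta$ would have the form $\xi+\sigma$. Then $(\eta,\xi)\geq|\xi|^2$, contrary to $|\eta|<|\xi|$.

(b) Let $M'$ be the submodule generated by the $w$-lift. It maps onto $L\otimes\xi$, and its weights have the form $w\lambda+\xi-\sigma$. If $M'\cap N\neq0$, it contains a nonzero $w$-primitive vector. By Lemma~\ref{leading}, some weight of $H$ then has the form $\eta=\xi-\sigma$. Again $(\eta,\xi)\geq|\xi|^2$, which is impossible. Thus $M'$ is a complement to $N$.
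\end{proof}

\subsection{Reduction to rank one}

\begin{lem}\label{cross}
Let $v$ be a $w$-lift and $\alpha$ a simple root of $B_w$. Write $d=\langle w\lambda,\alpha^\vee\rangle=\sum_i d_ip^i$ in base $p$. Let $S$ be the span of the vectors $f_\alpha^{(j)}v$, $0\leq j<q_\alpha$.
\begin{enumerate}
\item[$(a)$] If $S\cap N=0$, then an $s_\alpha w$-lift exists.
\item[$(b)$] If $S\cap N\neq0$, there is an $i$ with $d_i+1<p$ and $m=(d_i+1)p^i<q_\alpha$ such that $f_\alpha^{(m)}v$ is a nonzero $w$-primitive vector of $N$. In particular, $\xi-m\alpha$ is a weight of $H$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $G_\alpha R$ be the Levi decomposition of the minimal parabolic subgroup containing $B_w$ that corresponds to $\alpha$. The space of invariants $M^{K\cap R}$ is a module over $(K\cap G_\alpha)T$, and $S$ is the submodule generated by $v$. The image of $S$ in $L$ lies in the simple $G_\alpha$-module $L^R$. Thus $f_\alpha^{(j)}v$ has nonzero image exactly when $\binom dj\neq0$ in $k$. By Lucas' theorem, this means that no base $p$ digit of $j$ exceeds the corresponding digit of $d$.

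(a) Here $S$ embeds in $L$. Since $d<q_\alpha$, it contains $f_\alpha^{(d)}v$, which maps to a nonzero multiple of $v_{s_\alpha w}$. This vector is fixed by $K\cap R$. It is killed by $f_\alpha^{(j)}$ for $0<j<q_\alpha$, because its image is. So it is $s_\alpha w$-primitive.

(b) Let $m<q_\alpha$ be minimal with $0\neq f_\alpha^{(m)}v\in N$. This vector has the highest weight in the submodule $S\cap N$ and is fixed by $K\cap R$. Hence it is $w$-primitive.

Since $\binom dm=0$, the $i$-th digit of $m$ exceeds $d_i$ for some $i$. Put $m'=(d_i+1)p^i\leq m$. Then $\binom m{m'}\neq0$, and
\[
f_\alpha^{(m-m')}f_\alpha^{(m')}v=\binom m{m'}f_\alpha^{(m)}v\neq0.
\]
Also $f_\alpha^{(m')}v\in N$, because $\binom d{m'}=0$. So $m=m'$ by minimality. The last assertion follows from Lemma~\ref{leading}.
\end{proof}

\begin{prop}\label{rankone}
If \eqref{ext} does not split, then case $(b)$ of Lemma~\ref{cross} occurs for some $w$ and $\alpha$.
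\end{prop}

\begin{proof}
Join a Weyl chamber in which $\xi$ is dominant to one in which $-\xi$ is dominant by a gallery. The first chamber has a lift, by Lemma~\ref{ends}(a). If case (b) of Lemma~\ref{cross} never occurs, then so does each later chamber. Lemma~\ref{ends}(b) then splits the sequence.
\end{proof}

\subsection{The possible weights}
Case (b) of Lemma~\ref{cross} says that the long vector $F^*\gamma$ is close to a short segment of a root line. This leaves very few possibilities.

\begin{lem}\label{numerical}
Assume $q\geq p$. Let $0\neq\gamma\in X$ and $\alpha\in\Phi$, and let $m=ap^i<q_\alpha$ with $1\leq a<p$. Suppose that $\eta=F^*\gamma-m\alpha$ satisfies $|\eta|\leq|\gamma|$. Then one of the following holds:
\begin{enumerate}
\item[$(a)$] $q=p$, $\gamma=\alpha'$, $m=p-1$ and $\eta=\alpha$;
\item[$(b)$] $q=p$ is odd, $G$ has type $C_n$, $\alpha=2\gamma$, $m=\frac{p\pm1}2$ and $\eta=\mp\gamma$;
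\item[$(c)$] $p=2$, $\alpha'=2\gamma$ and $\eta=0$;
\item[$(d)$] $q=2$, $m=1$, $G$ has type $A_2$, $C_n$ or $G_2$, and $0<|2\gamma-\alpha'|^2\leq\frac13|\alpha'|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $t=m/q_\alpha$. Then $t=a/p^j$ with $j\geq1$, so $0<t\leq1-1/p$. We have $\eta=F^*(\gamma-t\alpha')$. Scale the inner product so that $|\alpha'|=1$. Write $\gamma=\frac c2\alpha'+\gamma_\perp$, where $c=\langle\gamma,\alpha'^\vee\rangle\in\Z$ and $\gamma_\perp$ is orthogonal to $\alpha'$. The hypothesis becomes
\begin{equation}\label{ineq}
(q^2-1)|\gamma_\perp|^2+q^2\Big(\frac c2-t\Big)^2\leq\frac{c^2}4.
\end{equation}
This fails for $c\leq0$.

Let $c\geq2$. Then
\[
q\Big(\frac c2-t\Big)\geq q\Big(\frac c2-1\Big)+\frac qp\geq\frac c2.
\]
So equality holds throughout, and $\gamma_\perp=0$. This forces $c=2$, $q=p$ and $t=1-1/p$, which is (a).

Let $c=1$ and $p$ be odd. If $j\geq2$, then $t<\frac13$. Hence $|\frac12-t|\geq\frac1{2p}$ in all cases, with equality only for $t=\frac{p\pm1}{2p}$. By \eqref{ineq}, equality holds, $q=p$ and $\gamma_\perp=0$. Only the long roots in type $C_n$ lie in $2X$. For this type and $q=p$ we have $\alpha'=\alpha$, so we get (b).

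Let $c=1$ and $p=2$, so that $t=2^{-j}$. If $j\geq2$, then \eqref{ineq} gives $q\leq2$. But then $q_\alpha=2$ and $j=1$, a contradiction. Thus $t=\frac12$, and the weight $\delta=2\gamma-\alpha'=2\gamma_\perp$ satisfies $(q^2-1)|\delta|^2\leq1$. If $\delta=0$, we get (c).

If $\delta\neq0$, it pairs nontrivially with some long root, so $|\delta|^2\geq\frac14$. Hence $q^2\leq5$, which means $q=2$ and $|\delta|^2\leq\frac13$. The only types with a nonzero weight whose squared length is at most one third of that of a long root are $A_2$, $C_n$ and $G_2$. This is (d).
\end{proof}

\section{Vanishing of self extensions}\label{s5}

\begin{prop}\label{vanish}
Assume $q\geq p$. If $\cH^1(Q_\nu)\neq0$, then one of the following holds:
\begin{enumerate}
\item[$1.$] $q=p$ is odd, $G$ has type $C_n$, and $\nu=\omega_1$;
\item[$2.$] $q=2$, and either $G$ has type $B_n$, $C_n$ or $G_2$, or $\Gamma=\SU_3(2)$.
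\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{sections}, $\nu\neq0$ and $\nu$ is a weight of $Y(\nu)$. So there is a nonsplit sequence \eqref{ext} with $H=H^0(\nu)$ and $\gamma=\nu$. Proposition~\ref{rankone} provides $w$, $\alpha$, $m$ and a nonzero $w$-primitive vector
\[
u=f_\alpha^{(m)}v\in L\otimes H
\]
of weight $w\lambda+\eta$, where $\eta=F^*\nu-m\alpha$ is a weight of $H$. We go through the cases of Lemma~\ref{numerical}.

Case (b) is conclusion 1. Case (c) contradicts \eqref{weights}, since $\alpha'/2\notin\Z\Phi$.

In case (d), it only remains to exclude $\Gamma=\SL_3(2)$. For this group $\eta=2\nu-\alpha$ is nonzero and shorter than a root, so $\eta\notin\Z\Phi$. But $\eta\equiv\nu$ gives $\nu\in\Z\Phi$, and hence $\eta\in\Z\Phi$, a contradiction.

Consider case (a). Here $|\nu|=|\alpha|$ and $\langle w\lambda,\alpha^\vee\rangle=p-2$. Since $f_\alpha f_\alpha^{(p-1)}=0$, we have $f_\alpha u=0$. By Lemma~\ref{leading}, the coefficient of $v_w$ in $u$ is a nonzero vector $h\in H_\alpha$. As $2\alpha$ is not a weight of $H$, the vector $u$ has no component in $L_{w\lambda-\alpha}\otimes H$. So the components of $f_\alpha u$ in $L_{w\lambda-\alpha}\otimes H$ and in $L_{w\lambda}\otimes H$ are $f_\alpha v_w\otimes h$ and $v_w\otimes f_\alpha h$. Therefore
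\[
f_\alpha v_w=0,\qquad f_\alpha h=0.
\]
The first equation gives $p-2=0$. Thus $q=p=2$.

Suppose $G$ is not of type $B_n$, $C_n$ or $G_2$. Then there is a root $\beta$ with $|\beta|=|\alpha|$ and $\langle\alpha,\beta^\vee\rangle=1$. The difference $\alpha-\beta$ is a root and $\alpha+\beta$ is not, so $[e_\beta,f_\alpha]=\pm f_{\alpha-\beta}$. By \eqref{weights}, both $e_\beta$ and $e_{\alpha-\beta}$ kill $h$. Hence
\[
e_{\alpha-\beta}\,e_\beta\, f_\alpha h=\pm e_{\alpha-\beta}f_{\alpha-\beta}h=\pm\langle\alpha,(\alpha-\beta)^\vee\rangle h=\pm h.
\]
This contradicts $f_\alpha h=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose $\Gamma$ is not on the list. Then $q\geq p$, and Proposition~\ref{vanish} gives $\cH^1(Q_\nu)=0$ for all $\nu$ and all $L$. So $\Ext^1_\Gamma(L,L)=0$ by \eqref{shapiro}.

Conversely, the five groups in part 2 have a quotient of order $p$, and so do $\Sp_2(2)$ and $\Sp_4(2)$. For these groups the trivial module has a self extension. For $\Sp_{2n}(p)$ with $p$ odd, self extensions exist by \cite{TZ,Pil}. Indeed, the Weil characters stay irreducible modulo $p$ and have values in a ramified field, so the conclusion of Corollary~\ref{lifts} fails for them. The groups $\Sp_{2n}(2)$ with $n\geq3$ are treated in Proposition~\ref{two}.
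\end{proof}

\section{Symplectic groups in odd characteristic}\label{s6}

In this section $p$ is odd, $G=\Sp_{2n}$ and $q=p$. Thus $K$ is the first Frobenius kernel. If $x_n=(p+s)/2$ with $s=\pm1$, we put
\[
\lambda^\flat=\lambda-s\ep_n.
\]
This operation interchanges the two values of $x_n$ allowed by (A1).

\subsection{The obstruction vector}

\begin{lem}\label{reduction}
$\Ext^1_\Gamma(L,L)\cong\Ext^1_{KT}(L\otimes p\ep_n,L\otimes V)$.
\end{lem}

\begin{proof}
The constants and the matrix coefficients of $V$ span a submodule $Q_0\oplus Q_{\omega_1}$ of $k[G]$. On each remaining section, $\cH^0$ and $\cH^1$ vanish by Lemma~\ref{sections} and Proposition~\ref{vanish}. Hence
\[
\Ext^1_\Gamma(L,L)\cong\cH^1(Q_{\omega_1})\cong\Hom_G(V(\omega_1),Y(\omega_1)).
\]
Let $\gamma$ be a nonzero weight of $Y(\omega_1)$. Then \eqref{small} holds for $H=V$, so Proposition~\ref{rankone} applies. In cases (a) and (b) of Lemma~\ref{numerical} we have $|\gamma|=|\eta|$, and therefore $|\gamma|=1$. It follows that every vector of weight $\omega_1$ in $Y(\omega_1)$ is fixed by $U$. So the space of homomorphisms above is the weight space $Y(\omega_1)_{\ep_1}$, which is isomorphic to $Y(\omega_1)_{\ep_n}$.
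\end{proof}

Take $H=V$ and $\gamma=\ep_n$ in \eqref{ext}. By Lemma~\ref{numerical}, case (b) of Lemma~\ref{cross} can occur only for $\alpha=2\ep_n$, and only if (A1) holds.

The root $2\ep_n$ is positive for $B$, and also in any chamber in which $\ep_n$ is dominant. A minimal gallery between these chambers does not cross its wall. Hence a $1$-lift $v$ exists. In the same way, an $s_{\alpha_n}$-lift can be carried to a chamber in which $-\ep_n$ is dominant. So \eqref{ext} splits as soon as an $s_{\alpha_n}$-lift exists. In particular, it always splits if (A1) fails.

If (A1) holds, define
\[
\ob(M)=f_{\alpha_n}^{(x_n)}v\in L\otimes V.
\]
This vector has weight $\lambda+(p-2x_n)\ep_n=\lambda^\flat$. It depends linearly on the class of \eqref{ext}, because $v$ is unique. By Lemma~\ref{cross} it is primitive, and if it is zero then an $s_{\alpha_n}$-lift exists. With Lemma~\ref{leading} we obtain the following.

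\begin{prop}\label{obstruction}
If {\rm(A1)} fails, then $\Ext^1_\Gamma(L,L)=0$. If {\rm(A1)} holds, then $\ob$ embeds $\Ext^1_\Gamma(L,L)$ in the space of primitive vectors of weight $\lambda^\flat$ in $L\otimes V$. This space has dimension at most one.
\end{prop}

\subsection{Primitive vectors in $L\otimes V$}
We use Kleshchev's theorem on normal indices \cite{Kle,BK}. Let $L'$ be the simple $\GL_r$-module with highest weight $\mu$, let $V'$ be the natural module, and put $y_i=\mu_i-i$. A highest weight vector in $V'^*\otimes L'$ has weight $\mu-\ep_i$ for some $i$. A nonzero one of this weight exists if and only if $i$ is \emph{normal}. This means that, for each $j$ with $i<j\leq r$, the number of entries among $y_{i+1},\dots,y_j$ congruent to $y_i-1$ modulo $p$ is at most the number congruent to $y_i$.

\begin{lem}\label{primitive}
Assume {\rm(A1)}. The module $L\otimes V$ contains a nonzero primitive vector of weight $\lambda^\flat$ if and only if {\rm(A2)} holds. Such a vector is fixed by $U$.
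\end{lem}

\begin{proof}
For $n=1$ this follows from $L\otimes V=L(\lambda+1)\oplus L(\lambda-1)$, where $L(-1)=0$. Let $n\geq2$.

Let $R$ be the unipotent radical of the standard parabolic subgroup with Levi subgroup $J=\GL_{n-1}\times\SL_2$. Grade modules by the sum of the first $n-1$ coordinates of the weight, and shift the grading of $L$ so that its top degree is $0$. Write $\g$ for the Lie algebra of $G$. Then
\[
V=V_1\oplus V_0\oplus V_{-1},\qquad \g_{-1}\cong V_1^*\boxtimes V_0,\qquad L_0=L'\boxtimes L''.
\]
Here $V_1$ and $V_0$ are the natural modules of the two factors of $J$, and $L'$ and $L''$ are simple. Let $v'$ be a highest weight vector of $L'$. Since $x_n\leq p-1$, the module $V_0\otimes L''$ is a direct sum of nonisomorphic restricted simple $\SL_2$-modules. Let $Z$ be the summand of highest weight $\langle\lambda^\flat,\alpha_n^\vee\rangle$, and let $z$ be its highest weight vector. Put
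\[
D=(V_1^*\otimes L')\boxtimes Z\subset\g_{-1}\otimes L_0.
\]

Identify $\g_{-1}$ with $\g_1^*$ by the invariant form. Consider the $J$-homomorphisms given by the action of $\g$:
\[
\g_{-1}\otimes L_0\xrightarrow{\ \pi\ }L_{-1}\xrightarrow{\ \iota\ }\Hom_k(\g_1,L_0)=\g_{-1}\otimes L_0.
\]
The map $\pi$ is surjective, and $\iota$ is injective because $L^R=L_0$. So $\Omega=\iota\pi$ has the same image as $\iota$. It preserves $D$, which is an isotypic component for $\SL_2$.

A vector of weight $\lambda^\flat$ has the form $u=u_0+u_1$, with $u_0\in L_0\otimes V_0$ and $u_1\in L_{-1}\otimes V_1$. Suppose that $u$ is nonzero and primitive. Then $u_0$ is killed by $e_{\alpha_n}$, and it is nonzero by Lemma~\ref{leading}. So we may assume $u_0=v'\boxtimes z$.

The condition $\g_1u=0$ says that $(e\otimes1)u_1=-(1\otimes e)u_0$ for all $e\in\g_1$. The action of $\g_1$ on $V_0$ corresponds to a nonzero $J$-homomorphism $V_0\to\g_{-1}\otimes V_1$, and there is only one such map up to a scalar. The condition therefore reads
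\begin{equation}\label{solve}
(\iota\otimes1)u_1=c\sum_{i<n}\big((b_i^*\otimes v')\boxtimes z\big)\otimes b_i
\end{equation}
for a fixed $c\in k^\times$.

Conversely, let $u_1$ solve \eqref{solve}. It is fixed by $U\cap J$, because the right-hand side is and $\iota$ is injective. The vector $u$ is killed by $\g_1$, and it is fixed by $R$ because $L\otimes V$ has top degree $1$. So $u$ is fixed by $U$.

The vectors $(b_i^*\otimes v')\boxtimes z$ generate $D$ as a $J$-module. Hence \eqref{solve} has a solution exactly when $\Omega$ is invertible on $D$. This holds exactly when $\Omega$ kills no nonzero highest weight vector of $D$.

To compute $\Omega$, regard $\g_{-1}\otimes L_0$ as the degree $-1$ part of the generalized Verma module induced from $L_0$. The Casimir element of $\g$ acts on that module by $(\lambda,\lambda+2\rho)$. On a highest weight vector for $J$ of degree $-1$ and weight $\kappa$, it acts as $(\kappa,\kappa+2\rho)+2\Omega$. A highest weight vector of $D$ has weight $\kappa=\lambda-\ep_i-s\ep_n$ with $i<n$. So $\Omega$ acts on it by
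\[
\tfrac12\big(x_i^2-(x_i-1)^2+x_n^2-(x_n-s)^2\big)=x_i+sx_n-1\equiv x_i-\tfrac12\pmod p.
\]
Thus $\Omega$ is invertible on $D$ if and only if no index $i<n$ with $x_i\equiv\frac12$ is normal for $L'$. Equivalently, the entries congruent to $\frac12$ among $x_1,\dots,x_{n-1}$ can be matched with distinct later entries of this list congruent to $-\frac12$. This is (A2).
\end{proof}

Proposition~\ref{obstruction} and Lemma~\ref{primitive} prove parts 1 and 2 of Theorem~\ref{mainsp}.

\subsection{Existence of self extensions}

\begin{lem}\label{embedding}
If $\lambda$ is admissible, then $\lambda^\flat$ is restricted and admissible, and $L(\lambda^\flat)$ embeds in $L\otimes V$.
\end{lem}

\begin{proof}
The weight $\lambda^\flat$ fails to be restricted only if $x_{n-1}=x_n+p$ and $s=1$, or $x_{n-1}=x_n+1$ and $s=-1$. In both cases $x_{n-1}\equiv\frac12$, which (A2) excludes. Condition (A2) is the same for $\lambda$ and $\lambda^\flat$.

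Lemma~\ref{primitive}, applied to both weights, gives nonzero homomorphisms
\[
\varphi\colon V(\lambda^\flat)\to L\otimes V\subset H^0(\lambda)\otimes V,\qquad
\psi\colon V(\lambda)\to L(\lambda^\flat)\otimes V.
\]
By contravariant duality and $V\cong V^*$, the map $\psi$ yields a nonzero map $L(\lambda^\flat)\to H^0(\lambda)\otimes V$. The space $\Hom_G(V(\lambda^\flat),H^0(\lambda)\otimes V)$ has dimension at most one, by the argument of Lemma~\ref{leading}. Hence $\varphi$ factors through $L(\lambda^\flat)$.
\end{proof}

For admissible $\lambda$, put
\[
\theta=\lambda+p\omega_n,\qquad \theta'=\theta-x_n\alpha_n=\lambda^\flat+p\omega_{n-1}.
\]

\begin{lem}\label{criterion}
If $\lambda$ is admissible and $\Ext^1_G(L(\theta),L(\theta'))\neq0$, then $\Ext^1_\Gamma(L,L)\neq0$.
\end{lem}

\begin{proof}
A nonsplit extension $E$ of $L(\theta)$ by $L(\theta')$ is a quotient of $V(\theta)$ \cite[II.2.14]{Jan}. Let $v$ be its highest weight vector. The weight space $E_{\theta'}$ is spanned by $f_{\alpha_n}^{(x_n)}v$, so this is a nonzero highest weight vector of $L(\theta')$.

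By Steinberg's tensor product theorem, $L\otimes p\omega_n$ and $L(\lambda^\flat)\otimes p\omega_{n-1}$ are the $KT$-summands of $L(\theta)$ and $L(\theta')$ containing the highest weight vectors. Pull $E$ back to the first summand, push it out to the second, and tensor with $-p\omega_{n-1}$. Then push out along the embedding of Lemma~\ref{embedding}. We obtain a sequence \eqref{ext} with $\ob(M)\neq0$. Now apply Lemma~\ref{reduction}.
\end{proof}

\begin{proof}[Proof of part $3$ of Theorem~\ref{mainsp}]
For $p$ large in terms of $n$, Lusztig's character formula holds in the Jantzen region \cite{AJS,Fie}. By the results of Cline, Parshall and Scott (\cite{CPS}; see \cite[II.C]{Jan}), we then have
\begin{equation}\label{cps}
\dim\Ext^1_G(L(\mu),L(\mu'))=\dim\Ext^1_G(L(\mu),H^0(\mu'))
\end{equation}
for $p$-regular dominant weights $\mu'<\mu$ in that region. We take $p\geq h$ large enough that the region contains all the weights used below.

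Let $A$ be the alcove whose upper closure contains $\theta$, and choose a weight $\mu\in A$. Let $r$ be the affine reflection in the hyperplane $\langle\,\cdot+\rho,\alpha_n^\vee\rangle=p$. Then $\theta'=r(\theta)$; put $\mu'=r(\mu)$. The reflection $s_{\alpha_n}$ permutes the positive roots other than $\alpha_n$, and $p$ does not divide $\langle\theta+\rho,\alpha_n^\vee\rangle=p+x_n$. Therefore $\theta'$ lies in the upper closure of $r(A)$. In particular, $\mu'$ is dominant.

Write $\langle\mu+\rho,\alpha_n^\vee\rangle=p+m$ with $0<m<p$, so that $\mu'=\mu-m\alpha_n$. The $\alpha_n$-string through $\mu$ in $V(\mu)$ is the Weyl module for $\SL_2$ of highest weight $p+m-1$. Its radical has highest weight $\mu'$. By Smith's theorem, $\mu'$ is a maximal weight of $\operatorname{rad}V(\mu)$. Hence
\[
\Ext^1_G(L(\mu),H^0(\mu'))\cong\Hom_G(\operatorname{rad}V(\mu),H^0(\mu'))\neq0.
\]
By \eqref{cps}, $V(\mu)$ has a quotient with exactly the two composition factors $L(\mu)$ and $L(\mu')$.

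Translation to the orbit of $\theta$ is exact. It takes $V(\mu)$, $L(\mu)$ and $L(\mu')$ to $V(\theta)$, $L(\theta)$ and $L(\theta')$, respectively \cite[II.7.11, II.7.15]{Jan}. So $\Ext^1_G(L(\theta),L(\theta'))\neq0$, and Lemma~\ref{criterion} completes the proof.
\end{proof}

\begin{rem}
For $p$-regular $\lambda$, self extensions of this kind were constructed in \cite{Pil}, also by means of Lusztig's formula. Condition (A2) appears only for singular weights. For example, the trivial module of $\Sp_{2n}(3)$ satisfies (A1) for every $n$, but it satisfies (A2) only for $n=1$.
\end{rem}

\section{Symplectic groups in characteristic two}\label{s7}

Let $G=\Sp_{2n}$ and $q=p=2$. As in \cite[Section~4.1]{GS}, the construction starts by tensoring with a two-dimensional module that comes from a linear character of the Lie algebra.

\begin{prop}\label{two}
Let $n\geq3$ and $\lambda=\omega_1+\dots+\omega_{n-1}$. Then $\Ext^1_\Gamma(L,L)\neq0$.
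\end{prop}

\begin{proof}
The dominant weights below $2\omega_1$ are $0$ and $\omega_2$. Let $A'\subset A$ be the submodules of $k[G]$ with sections $Q_0,Q_{\omega_2}$ and $Q_0,Q_{\omega_2},Q_{2\omega_1}$, respectively. By Lemma~\ref{sections}, $\cH^0(k[G]/A)=0$. So $\cH^1(A)$ embeds in $\Ext^1_\Gamma(L,L)$. In view of the exact sequence
\[
\cH^1(A)\to\cH^1(Q_{2\omega_1})\to\cH^2(A'),
\]
it suffices to show that $\cH^1(Q_{2\omega_1})\neq0$ and $\cH^2(A')=0$.

Put $\alpha=2\ep_n$ and $H=H^0(2\omega_1)=S^2V$. In characteristic $2$, the long root vectors do not lie in the derived subalgebra of $\operatorname{Lie}G$. This gives a $KT$-module $Z$ with basis $z$, $f_\alpha z$ of weights $0$, $-\alpha$, on which all other root vectors act by zero; compare \cite[II.12.2]{Jan}. The module $L\otimes Z\otimes2\alpha$ is an extension of $L\otimes2\alpha$ by $L\otimes\alpha$. The vector $b_n^2$ spans a $KT$-submodule of $H$ of weight $\alpha$. Pushing out, we obtain a sequence \eqref{ext} with $\gamma=\alpha$.

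Its $1$-lift is $v=v_1\otimes z$. Since $f_\alpha v_1=0$, we have $f_\alpha v=v_1\otimes b_n^2\neq0$. In a split sequence, the unique $1$-lift would be killed by $f_\alpha$. So the sequence does not split, and $\alpha$ is a weight of $Y(2\omega_1)$. Hence so is $2\omega_1$.

Suppose $Y(2\omega_1)$ has a weight $\gamma$ with $|\gamma|>2$. By Proposition~\ref{rankone}, $2\gamma$ is the sum of a root and a weight of $H$, so $|\gamma|\leq2$. This contradiction shows that the vectors of weight $2\omega_1$ are fixed by $U$. Lemma~\ref{sections} now gives $\cH^1(Q_{2\omega_1})\neq0$.

For the second claim, factor $F$ as the composition of the special isogenies
\[
G\xrightarrow{\ \tau\ }G'=\operatorname{Spin}_{2n+1}\xrightarrow{\ \tau'\ }G.
\]
The module $L$ is the Steinberg module of $\ker\tau$, so it is simple and projective over $\ker\tau$; see \cite{DS}. Therefore
\[
\cH^2(Q_\nu)\cong H^2\big(G',Y'_\nu\otimes(V(\nu)^*)^{\tau'}\big),\qquad
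(Y'_\nu)^\tau=\Hom_{\ker\tau}\big(L,L\otimes H^0(\nu)\big).
\]
By the argument of Lemma~\ref{leading}, the weights of $(Y'_\nu)^\tau$ are weights of $H^0(\nu)$. They lie in the image of $\tau^*$, which consists of the weights whose coordinates all have the same parity. For $\nu\in\{0,\omega_2\}$ and $n\geq3$, only the zero weight qualifies. So $G'$ acts trivially on $Y'_\nu$.

Since $H^2(G',k)=0$, it remains to show that $H^2(G',(V(\omega_2)^*)^{\tau'})=0$. The kernel of $\tau'$ is an extension of the Frobenius kernel of the vector group $V$ by $\mu_2$. Its cohomology in degree $j$ is $S^j(V^*)\cong H^0(j\omega_1)$ \cite[I.4.27]{Jan}. The Hochschild--Serre spectral sequence for $\ker\tau'$ thus has terms $\Ext^i_G(V(\omega_2),H^0(j\omega_1))$. These all vanish by \cite[II.4.13]{Jan}, and so $\cH^2(A')=0$.
\end{proof}

\end{document}
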